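\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Rectifiability and self-similarity numbers of Radon measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
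\newtheorem{ex}[equation]{Example}

\begin{document}

\begin{abstract}
Let $\mu$ be a Radon measure on $\R^{d}$, and let $1<\lambda_{1}\le\lambda_{2}<\infty$. Write $\zeta_{\mu}(x,r)$ for the Wasserstein distance from the normalised blow-up of $\mu$ in $B(x,r)$ to the rotated blow-ups in the balls $B(x,\lambda r)$, $\lambda_{1}\le\lambda\le\lambda_{2}$. I prove that
\[ \int_{0}^{1}\zeta_{\mu}(x,r)^{2}\,\frac{dr}{r} \]
is finite almost everywhere on the part of $\mu$ which is a sum of rectifiable measures of dimensions $0,\ldots,d$, and infinite almost everywhere on the rest. There are no doubling or density hypotheses. J. Azzam, G. David and T. Toro had obtained rectifiability for doubling measures from the finiteness of $\int_{0}^{1}\zeta_{\mu}(x,r)\log(1/r)\,dr/r$, and suggested that the logarithm might be unnecessary. The theorem confirms this, and identifies $2$ as the correct exponent. The corresponding Carleson condition characterises uniform rectifiability.
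\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Blow-ups and $\zeta$-numbers}
Throughout, $\mu$ is a non-zero Radon measure on $\R^{d}$, and $\mu(\psi):=\int\psi\,d\mu$. Balls are open, and $\B:=B(0,1)$. Two parameters $1<\lambda_{1}\le\lambda_{2}<\infty$ are fixed once and for all, and implicit constants may always depend on $d,\lambda_{1},\lambda_{2}$.

\begin{definition}[Wasserstein norm]
For a difference $T$ of two Radon measures, and a ball $B$, set
\[ \|T\|_{B}:=\sup\{|T(\psi)| : \psi \text{ is $1$-Lipschitz and vanishes outside } B\}. \]
\end{definition}

For $x\in\spt\mu$ and $r>0$, the \emph{blow-up} of $\mu$ in $B(x,r)$ is
\[ \mu_{x,r}:=\frac{T_{x,r\sharp}\mu}{\mu(B(x,r))},\qquad T_{x,r}(z):=\frac{z-x}{r}. \]
The paper concerns the speed at which $\mu_{x,r}$ changes as $r\to0$.

\begin{definition}[$\zeta$-numbers]
For $x\in\spt\mu$ and $r>0$, let
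\[ \zeta_{\mu}(x,r):=\inf\{\|\mu_{x,r}-R_{\sharp}\mu_{x,\lambda r}\|_{\B} : \lambda\in[\lambda_{1},\lambda_{2}],\ R\in O(d)\}. \]
For a fixed $\lambda>1$, let $\zeta^{\lambda}_{\mu}(x,r):=\|\mu_{x,r}-\mu_{x,\lambda r}\|_{\B}$.
\end{definition}

The numbers $\zeta_{\mu}$ are due to J. Azzam, G. David and T. Toro \cite{ADT2}, who denote them by $\alpha_{\mathcal{G}}$. Evidently $\zeta_{\mu}\le\zeta_{\mu}^{\lambda}\le2$ for $\lambda\in[\lambda_{1},\lambda_{2}]$. Both are Borel functions, since the suprema and infima can be restricted to countable sets.

The definition compares $\mu$ only with itself, and mentions neither planes nor a dimension. In this respect it differs from the $\alpha$-numbers of X. Tolsa \cite{To1}, which I recall next, normalised as in \cite{ATT}. Let $\calH^{n}$ be the multiple of Hausdorff measure which gives mass one to the unit ball of $\R^{n}$. For an $n$-dimensional linear subspace $V$, write $\sigma_{V}:=\calH^{n}|_{V}$.

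\begin{definition}[Flat measures and $\alpha$-numbers]
For $n\in\{0,\ldots,d\}$, let $\calF_{n}$ consist of the \emph{flat} measures $c\calH^{n}|_{L}$, where $c>0$ and $L$ is an affine $n$-plane. Set
\[ \alpha^{n}_{\mu}(x,r):=\inf_{\sigma\in\calF_{n}}\|\mu_{x,r}-\sigma\|_{\B}\le1. \]
\end{definition}

\subsection{Main results}
A measure is \emph{$n$-rectifiable} if it is absolutely continuous with respect to $\calH^{n}$ and carried by countably many Lipschitz images of $\R^{n}$. For $n=0$, this means purely atomic. A measure is \emph{rectifiable} if it is a sum of $n$-rectifiable measures, $0\le n\le d$. By exhaustion, there is a Borel set $\Sigma$, maximal up to $\mu$ null sets, for which $\mu|_{\Sigma}$ is rectifiable. I write $\mu_{\mathrm{rect}}:=\mu|_{\Sigma}$ and $\mu_{u}:=\mu-\mu_{\mathrm{rect}}$.

Mattila and Preiss observed that if the blow-ups of a measure converge almost everywhere, then the limits are flat almost everywhere, see \cite{Ma}. Azzam, David and Toro asked how much approximate self-similarity is needed for rectifiability. They work with \emph{doubling} measures, for which $\mu(B(x,2r))\le D\mu(B(x,r))$ whenever $x\in\spt\mu$ and $r>0$. For such measures, \cite[Theorem 1.2 and Section 8]{ADT2} show that $\mu$ is rectifiable on the set of points satisfying
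\begin{equation}\label{ADTcond}
\int_{0}^{1}\zeta_{\mu}(x,r)\log\tfrac{1}{r}\,\frac{dr}{r}<\infty.
\end{equation}
If rotations are excluded from the definition of $\zeta_{\mu}$, they obtain a cover by Lipschitz graphs without the logarithm. With rotations allowed, they leave the need for the logarithm open, remarking that it may be an artifact of their proof \cite[Section 1.1]{ADT2}. The aim stated there is a characterisation of rectifiable doubling measures, and \eqref{ADTcond} is too strong to provide one, see Example \ref{exSmall}.

The analogous problem for the $\alpha$-numbers, from the companion paper \cite{ADT1}, is by now well understood. T. Orponen \cite{Or} showed that on the real line the first powers in \cite{ADT1} can be replaced by squares. In higher dimensions, one has the following result of Azzam, Tolsa and Toro.

\begin{thm}[\cite{ATT}]\label{ATT}
Let $0<n<d$, and let $\nu$ be a Radon measure on $\R^{d}$. Assume that
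\[ \limsup_{r\to0}\frac{\nu(B(x,2r))}{\nu(B(x,r))}<\infty\quad\text{and}\quad\int_{0}^{1}\alpha^{n}_{\nu}(x,r)^{2}\,\frac{dr}{r}<\infty \]
for $\nu$ almost every $x$. Then $\nu$ is $n$-rectifiable.
\end{thm}

The same paper shows that the first hypothesis cannot be omitted. D. D\k{a}browski \cite{Da1,Da2} characterised $n$-rectifiability without it, using a stronger distance to flat measures. These results do not settle the problem for the $\zeta$-numbers. The triangle inequality bounds the distance from $\mu_{x,r}$ to the flat measures only by a sum of $\zeta$-numbers over \emph{all} smaller scales, and under a square summability hypothesis this sum may diverge.

The main result is that squares nevertheless suffice, for every Radon measure, and that the condition is also necessary.

\begin{thm}\label{main}
Let $\mu=\mu_{\mathrm{rect}}+\mu_{u}$ be a Radon measure on $\R^{d}$, and let
\[ \calS^{2}(\mu)(x):=\int_{0}^{1}\zeta_{\mu}(x,r)^{2}\,\frac{dr}{r},\qquad x\in\spt\mu. \]
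\begin{itemize}
\item[(a)] $\calS(\mu)(x)<\infty$ for $\mu_{\mathrm{rect}}$ almost every $x$. This remains true with $\zeta^{\lambda}_{\mu}$ in place of $\zeta_{\mu}$, for any $\lambda>1$.
\item[(b)] $\calS(\mu)(x)=\infty$ for $\mu_{u}$ almost every $x$.
\end{itemize}
\end{thm}

Since $\zeta_{\mu}^{2}\le2\zeta_{\mu}$, part (b) removes both the logarithm and the doubling hypothesis from the theorem of Azzam, David and Toro. The choice $\lambda_{1}=\lambda_{2}=2$ gives a particularly simple statement.

\begin{cor}
A Radon measure $\mu$ on $\R^{d}$ is rectifiable if and only if
\[ \int_{0}^{1}\|\mu_{x,r}-\mu_{x,2r}\|_{\B}^{2}\,\frac{dr}{r}<\infty\qquad\text{for $\mu$ almost every }x. \]
\end{cor}

No other exponent works: (a) fails for every $p<2$ and (b) for every $p>2$, see Section \ref{examples}.

Behind part (b) lies an estimate which involves only boundedly many scales. For doubling measures it holds in every ball.

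\begin{thm}\label{mainDoubling}
Let $\mu$ be doubling with constant $D$. There is $C=C(d,\lambda_{1},\lambda_{2},D)\ge1$ such that, for all $x\in\spt\mu$ and $r>0$,
\[ \min_{0\le n\le d}\alpha_{\mu}^{n}(x,r)\le\frac{C}{\mu(B(x,r))}\int_{B(x,Cr)}\int_{r}^{Cr}\zeta_{\mu}(y,t)\,\frac{dt}{t}\,d\mu(y). \]
\end{thm}

There is also a quantitative counterpart of Theorem \ref{main}. A measure $\mu$, not a point mass, is \emph{$s$-regular} if $\mu(B(x,r))\sim r^{s}$ for $x\in\spt\mu$ and $0<r<\diam\spt\mu$. An $n$-regular measure is \emph{uniformly $n$-rectifiable} if each of these balls has a fixed fraction of its measure in the image of an $n$-dimensional ball of radius $r$ under a map with bounded Lipschitz constant.

\begin{thm}\label{mainUR}
Let $0<s<d$, and let $\mu$ be $s$-regular. Then
\begin{equation}\label{carleson}
\int_{B(x,R)}\int_{0}^{R}\zeta_{\mu}(y,r)^{2}\,\frac{dr}{r}\,d\mu(y)\le CR^{s},\qquad x\in\spt\mu,\ 0<R<\diam\spt\mu,
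\end{equation}
holds for some $C$ if and only if $s$ is an integer and $\mu$ is uniformly $s$-rectifiable.
\end{thm}

The proofs use the structure of the similarity group, and I do not know the answer to the following.

\begin{question}
Does Theorem \ref{main}(b) remain true if the maps $R/\lambda$ implicit in $\zeta_{\mu}$ are replaced by arbitrary linear maps with singular values in $[1/\lambda_{2},1/\lambda_{1}]$?
\end{question}

\subsection{Plan of the paper, and the ideas in the proofs}
Most of the novelty is in Theorem \ref{main}(b), which occupies Sections \ref{exact}--\ref{proofB}. Section \ref{exact} treats exact self-similarity. Section \ref{comparison} contains the main estimate, which bounds $\alpha$-numbers linearly by $\zeta$-numbers near a flat measure. Section \ref{flatness} shows that the finiteness of $\calS(\mu)$ forces the blow-ups to approach flat measures. In particular, pointwise doubling is a conclusion rather than a hypothesis. Section \ref{proofB} combines these facts with Theorem \ref{ATT}. Part (a) and Theorem \ref{mainUR} are proved in Section \ref{partA}.

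The guiding idea comes from Orponen's comparison of $\alpha$-numbers and Haar coefficients in \cite[Section 2]{Or}. He has to estimate a measure against a function rougher than the available test functions. He splits off a regular part and moves the remainder to smaller scales, where it costs only a small multiple of the quantity being estimated. I use this idea twice. In Section \ref{comparison}, a linearisation argument, of the kind familiar from De Giorgi's regularity theory, controls $\mu$ only against smooth functions. Lipschitz functions are then reached by moving the remainder to a small scale $\eta$, where self-similarity bounds it by $\eta$ times the original quantity. In Section \ref{partA}, the rough function is the indicator of a ball, and the argument is a spherical form of Orponen's ``Tail--Tip'' inequality.

Part (a) is close to known results. Its main input is a theorem of Tolsa \cite{To2}, and square functions for the masses of the balls $B(x,r)$ and $B(x,2r)$ were estimated in \cite{CGLT,TT}. I give a direct proof which covers every $\lambda$ and every Radon measure.

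\section{Exactly self-similar measures}\label{exact}

A similarity $G$ of $\R^{d}$ is called \emph{admissible} if its ratio $s(G)$ lies in $[1/\lambda_{2},1/\lambda_{1}]$. For every similarity,
\begin{equation}\label{scaling}
\|G_{\sharp}T\|_{G(B)}=s(G)\|T\|_{B}.
\end{equation}
Suppose that $\zeta_{\mu}(y,t)<\delta$, as witnessed by $\lambda$ and $R$. Let $G(z):=y+R(z-y)/\lambda$ and $c:=\mu(B(y,t))/\mu(B(y,\lambda t))$. Then $G$ is admissible, $G(y)=y$ and $c\in(0,1]$. Since $R\circ T_{y,\lambda t}=T_{y,t}\circ G$, one has
\begin{equation}\label{approxSym}
\|\mu-cG_{\sharp}\mu\|_{B(y,t)}<\delta\,t\,\mu(B(y,t)).
\end{equation}

Weak convergence is tested against compactly supported continuous functions. By the Arzel\`a--Ascoli theorem, it implies convergence in every seminorm $\|\cdot\|_{B}$.

The first lemma rests on a standard conjugation trick.

\begin{lemma}\label{group}
Let $\Gamma$ be a closed group of similarities, and let $0\in Y\subset\R^{d}$. Assume that every $y\in Y$ is fixed by an admissible element of $\Gamma$. Then $\Gamma$ contains the translation $\tau_{b}(z)=z+b$ for every $b\in\operatorname{span}Y$.
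\end{lemma}

\begin{proof}
Let $g=sR\in\Gamma$ be admissible and fix $0$. Choose $k_{i}\to\infty$ with $R^{k_{i}}\to\mathrm{Id}$. If $h(z)=Az+b$ lies in $\Gamma$, then
\[ g^{k_{i}}hg^{-k_{i}}(z)=R^{k_{i}}AR^{-k_{i}}z+s^{k_{i}}R^{k_{i}}b\to Az. \]
Hence $A\in\Gamma$, and so $\tau_{b}\in\Gamma$. The set $W:=\{b:\tau_{b}\in\Gamma\}$ is a closed additive group, invariant under the linear parts of the elements of $\Gamma$. It is a linear subspace, because $\lfloor ts^{-k_{i}}\rfloor g^{k_{i}}(b)\to tb$ for $b\in W$ and $t\in\R$. Finally, if $h$ is admissible and fixes $y$, then $y=\sum_{i\ge0}A^{i}b\in W$.
\end{proof}

For tangent measures of doubling measures, the next lemma is contained in \cite[Sections 3--4]{ADT2}.

\begin{lemma}\label{limits}
Let $\mu_{j}\to\nu\neq0$ weakly. Call $y\in\R^{d}$ \emph{good} if, for every integer $m\ge1$, there are $y_{j}\in\spt\mu_{j}$ and $t_{j}\in[m,2m]$ such that $y_{j}\to y$ and $\zeta_{\mu_{j}}(y_{j},t_{j})\to0$. Then all good points lie in $\spt\nu$. If all points of $\spt\nu$ are good, then $\nu$ is flat.
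\end{lemma}

\begin{proof}
Let $y$ be good. Apply \eqref{approxSym} and pass to a subsequence. This gives an admissible $G$ fixing $y$, and $c\in[0,1]$, with $\nu=cG_{\sharp}\nu$ in $B(y,m)$. Letting $m\to\infty$ along a subsequence, one finds such a pair with $\nu=cG_{\sharp}\nu$ in $\R^{d}$. Then $c>0$, and $\spt\nu$ is $G$-invariant. As $G^{k}(z)\to y$ for all $z$, it follows that $y\in\spt\nu$.

For the second claim, translate so that $0\in\spt\nu$. Let $\Gamma$ consist of the similarities $G$ with $\nu=c(G)G_{\sharp}\nu$ for some $c(G)>0$. This is a closed group, and $c$ is a continuous homomorphism. By Lemma \ref{group}, $\Gamma$ contains the translations along $V:=\operatorname{span}(\spt\nu)$. If $g\in\Gamma$ is admissible and fixes $0$, then for $b\in V$
\[ c(\tau_{b})=c(g^{k}\tau_{b}g^{-k})=c(\tau_{g^{k}(b)})\to1. \]
So $\nu$ is a translation invariant measure on $V$, and hence flat.
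\end{proof}

\section{Comparison of $\alpha$-numbers and $\zeta$-numbers}\label{comparison}

The goal of this section is a stable version of Lemma \ref{limits}. It is essential that the conclusion is linear in $\delta$.

\begin{proposition}\label{stability}
There is $M=M(d,\lambda_{1},\lambda_{2})\ge10$ with the following property. Let $V$ be a linear subspace of dimension $n\in\{0,\ldots,d\}$, let $\mu$ be a Radon measure, and let $\delta>0$. Assume that
\begin{itemize}
\item[(i)] $\|\mu-\sigma_{V}\|_{B(0,M)}\le1/M$,
\item[(ii)] $\mu(\{z\in B(0,M):\dist(z,V)\ge1/M\})\le\delta$,
\item[(iii)] for every $y\in V\cap B(0,2)$, there are $c\in(0,1]$ and an admissible $G$, with fixed point in $B(y,1/M)$, such that $\|\mu-cG_{\sharp}\mu\|_{B(0,M)}\le\delta$.
\end{itemize}
Then $\inf_{\sigma\in\calF_{n}}\|\mu-\sigma\|_{\B}\le M\delta$.
\end{proposition}

The proof needs coordinates on $\calF_{n}$ near $\sigma_{V}$. Let $P$ be the finite-dimensional space of pairs $p=(a,A)$, where $a\in\R$ and $A\colon V\to V^{\perp}$ is affine, and fix a norm on $P$. Put
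\begin{align*}
\sigma[p](\psi)&:=(1+a)\int\psi(u+A(u))\,d\sigma_{V}(u),\\
\dot{\sigma}[p](\psi)&:=\int\big(a\psi(u)+A(u)\cdot\nabla^{\perp}\psi(u)\big)\,d\sigma_{V}(u),
\end{align*}
where $\nabla^{\perp}$ is the gradient along $V^{\perp}$. Thus $\sigma[p]\in\calF_{n}$ for $a>-1$. For $\psi\in C_{c}^{\infty}$, the function $p\mapsto\sigma[p](\psi)$ is smooth, and its differential at $0$ is $p\mapsto\dot{\sigma}[p](\psi)$. Let
\[ \calT:=\{\dot{\sigma}[p]:p\in P\}, \]
a finite-dimensional space of distributions.

\begin{lemma}\label{chart}
Let $B$ be a ball meeting $V$. There are $\psi_{1},\ldots,\psi_{l}\in C_{c}^{\infty}(B)$ such that, for all $p,q$ near $0$,
\[ \|\sigma[p]-\sigma[q]\|_{B}\sim_{B}|p-q|\sim_{B}\max_{i}|(\sigma[p]-\sigma[q])(\psi_{i})|. \]
If $\sigma_{j}\in\calF_{n}$ and $\|\sigma_{j}-\sigma_{V}\|_{B}\to0$, then $\sigma_{j}=\sigma[p_{j}]$ for large $j$, with $p_{j}\to0$.
\end{lemma}

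\begin{proof}
The distribution $\dot{\sigma}[p]$ vanishes in $B$ only for $p=0$. So the $\psi_{i}$ can be chosen to make $p\mapsto(\sigma[p](\psi_{i}))_{i}$ an immersion at $0$, hence bi-Lipschitz near $0$. The maximum is $\lesssim_{B}\|\sigma[p]-\sigma[q]\|_{B}$, and this is $\lesssim_{B}|p-q|$ by the definition of $\sigma[p]$.

For the last claim, the distance from any point of $V\cap B$ to the plane of $\sigma_{j}$ tends to zero. Hence the planes converge to $V$, and then the densities converge to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
Suppose that the statement fails for every integer $M=j\ge10$, with counterexamples $\mu_{j},\delta_{j}$. I will pass to subsequences without changing the notation. After rotations, one may assume that $V$ does not depend on $j$. Then $\mu_{j}\to\sigma_{V}$ weakly, and
\[ j\delta_{j}<e_{j}:=\inf_{\sigma\in\calF_{n}}\|\mu_{j}-\sigma\|_{\B}\le1/j. \]
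Choose $\sigma_{j}\in\calF_{n}$ with $\|\mu_{j}-\sigma_{j}\|_{\B}\le2e_{j}$. By Lemma \ref{chart}, $\sigma_{j}=\sigma[p_{j}]$ with $p_{j}\to0$. Set
\[ T_{j}:=\frac{\mu_{j}-\sigma_{j}}{e_{j}}. \]
By (ii), and since $p_{j}\to0$,
\begin{equation}\label{offPlane}
\|T_{j}\|_{B}\to0\qquad\text{whenever }\overline{B}\cap V=\emptyset.
\end{equation}

Fix a countable dense set $Y\subset V\cap B(0,2)$ containing $0$. For $y\in Y$, let $c_{j,y}$ and $G_{j,y}$ be given by (iii), and write $S_{j,y}:=c_{j,y}(G_{j,y})_{\sharp}$. By a diagonal argument, $c_{j,y}\to c_{y}$ and $G_{j,y}\to G_{y}$ for all $y\in Y$. The map $G_{y}$ is admissible and fixes $y$, and $\sigma_{V}=c_{y}(G_{y})_{\sharp}\sigma_{V}$. Therefore
\[ G_{y}(V)=V\quad\text{and}\quad c_{y}=s_{y}^{n},\qquad\text{where } s_{y}:=s(G_{y}). \]

Fix $y\in Y$ and $k\ge0$. Telescoping (iii) with the help of \eqref{scaling} gives $\|\mu_{j}-S_{j,y}^{k}\mu_{j}\|_{B}\le k\delta_{j}=o(e_{j})$ for every fixed ball $B$ and large $j$. Also, $S_{j,y}^{k}\sigma_{j}=\sigma[q_{j}]$ for large $j$, where $q_{j}=q_{j}(y,k)\to0$. Consequently,
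\begin{equation}\label{cocycle}
S_{j,y}^{k}T_{j}-T_{j}=\frac{\sigma[p_{j}]-\sigma[q_{j}]}{e_{j}}+o(1)
\end{equation}
in every seminorm $\|\cdot\|_{B}$.

\smallskip
\emph{Step 1: the sequence $T_{j}$ is bounded in every ball.} Use \eqref{cocycle} with $y=0$. For large $j$, the ball $B':=B(0,s_{0}^{k}/2)$ lies in $\B\cap G_{j,0}^{k}(\B)$. Since $\|T_{j}\|_{\B}\le2$, the left hand side of \eqref{cocycle} is bounded in $\|\cdot\|_{B'}$. By Lemma \ref{chart}, $|p_{j}-q_{j}|=O(e_{j})$, so the right hand side is also bounded in $\|\cdot\|_{\B}$. Hence $\|S_{j,0}^{k}T_{j}\|_{\B}$ is bounded. By \eqref{scaling}, $T_{j}$ is then bounded in $B(0,s_{0}^{-k}/2)$, and $k$ was arbitrary.

It follows that a subsequence of $T_{j}$ converges to a distribution $T$ of order at most one. Moreover,
\begin{equation}\label{C1}
T_{j}(\psi_{j})\to T(\psi)\qquad\text{if $\psi_{j}\to\psi$ in $C^{1}$, with supports in a fixed ball.}
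\end{equation}

\smallskip
\emph{Step 2: $T\in\calT$.} By \eqref{offPlane}, $T$ is supported on $V$. A distribution of order at most one supported on $V$ has the form
\[ T(\psi)=f(\psi|_{V})+h(\nabla^{\perp}\psi|_{V}), \]
where $f$ and $h$ are uniquely determined distributions on $V$, with values in $\R$ and $V^{\perp}$, see \cite[Theorem 2.3.5]{Ho}. In these terms, $\calT$ consists of the pairs with $f$ constant and $h$ affine.

For a similarity $G$ with $G(V)=V$, let $S_{G}:=s(G)^{n}G_{\sharp}$. This defines a group action. If $G'$ is the linear part of $G$, then $S_{G}$ acts by
\begin{equation}\label{action}
(f,h)\mapsto(f\circ G^{-1},\,G'\circ h\circ G^{-1}).
\end{equation}
In particular it preserves $\calT$, so
\[ \Gamma:=\{G: G(V)=V\text{ and }S_{G}T-T\in\calT\} \]
is a closed group.

Consider \eqref{cocycle} with $k=1$ and $y\in Y$. By Step 1 and Lemma \ref{chart}, $(p_{j}-q_{j})/e_{j}$ is bounded, so along a subsequence the right hand side converges to an element of $\calT$. By \eqref{C1}, the left hand side converges to $S_{G_{y}}T-T$. Thus $G_{y}\in\Gamma$ for all $y\in Y$, and Lemma \ref{group} shows that $\Gamma$ contains all translations along $V$.

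The derivatives $\nabla f$ and $\nabla^{2}h$ do not change when an element of $\calT$ is added to $T$. They are therefore translation invariant, that is, constant. They are also unchanged by $S_{G_{0}}$. On the other hand, \eqref{action} shows that $S_{G_{0}}$ multiplies their Euclidean norms by $1/s_{0}>1$. Hence both vanish, and $T=\dot{\sigma}[p]$ for some $p\in P$. (If $n=0$, this is immediate from the form of $T$.)

\smallskip
\emph{Step 3: decay in small balls.} Replace $p_{j}$ by $p_{j}+e_{j}p$, and redefine $\sigma_{j}$, $T_{j}$ and $q_{j}$ accordingly. The new sequence $T_{j}$ is bounded in every ball and satisfies \eqref{offPlane} and \eqref{cocycle}. It also satisfies \eqref{C1} with $T=0$. By the definition of $e_{j}$,
\begin{equation}\label{lower}
\|T_{j}\|_{\B}\ge1.
\end{equation}
Now the left hand side of \eqref{cocycle} tends to zero in the sense of distributions. Testing with the functions $\psi_{i}$ of Lemma \ref{chart} gives $|p_{j}-q_{j}|=o(e_{j})$. Hence
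\[ \|S_{j,y}^{k}T_{j}-T_{j}\|_{B}\to0 \]
for all $y\in Y$, all $k\ge0$ and all balls $B$.

Write $N(B):=\limsup_{j}\|T_{j}\|_{B}<\infty$. For large $j$, one has $B(y,s_{y}^{k}/2)\subset G_{j,y}^{k}(B(y,1))$, so \eqref{scaling} gives
\[ N(B(y,s_{y}^{k}/2))\le s_{y}^{k(n+1)}N(B(0,3)). \]
Choosing the largest $k$ with $s_{y}^{k}/2\ge\eta$ leads to
\begin{equation}\label{decay}
N(B(y,\eta))\le(2\lambda_{2}\eta)^{n+1}N(B(0,3)),\qquad y\in Y,\ 0<\eta\le\tfrac12.
\end{equation}

\smallskip
\emph{Step 4: from smooth to Lipschitz test functions.} Fix $0<\eta<1/10$. Let $\psi$ be $1$-Lipschitz and vanish outside $\B$, and let $\psi_{\eta}$ be its mollification at scale $\eta$. As $\psi$ varies, the functions $\psi_{\eta}$ form a precompact set in $C^{1}$. So $T_{j}(\psi_{\eta})\to0$ uniformly in $\psi$, by \eqref{C1}.

The remainder $\psi-\psi_{\eta}$ is $2$-Lipschitz, is bounded by $\eta$, and vanishes outside $B(0,1+\eta)$. Cover this ball by boundedly overlapping balls $B_{i}$ of radius $\eta$ which meet it. Let $\theta_{i}$ be a subordinate partition of unity with Lipschitz constants $\lesssim1/\eta$. The functions $\theta_{i}(\psi-\psi_{\eta})$ have Lipschitz constants $\lesssim1$, and therefore
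\[ N(\B)\lesssim\sum_{i}N(B_{i}). \]
By \eqref{offPlane}, only the balls with $\overline{B_{i}}\cap V\neq\emptyset$ contribute. There are $\lesssim\eta^{-n}$ of them, and each lies in $B(y,3\eta)$ for some $y\in Y$. Thus \eqref{decay} yields
\[ N(\B)\lesssim\eta\,N(B(0,3)). \]
Letting $\eta\to0$ contradicts \eqref{lower}.
\end{proof}

The constant $M$ is fixed from now on. The proposition will be used in the following form.

\begin{cor}\label{usable}
There is $\epsilon_{1}=\epsilon_{1}(d,\lambda_{1},\lambda_{2})>0$ with the following property. Let $x\in\spt\mu$ and $r>0$, let $V$ be a linear subspace of dimension $n$, and let $F\subset\spt\mu$ be a Borel set. Assume that
\[ \|\mu_{x,r}-\sigma_{V}\|_{B(0,6M)}\le\epsilon_{1}\quad\text{and}\quad\mu(B(x,3r)\setminus F)\le\epsilon_{1}\mu(B(x,r)). \]
Then
\begin{align*}
\alpha^{n}_{\mu}(x,r)\,\mu(B(x,r))&\lesssim\int_{F\cap B(x,3r)}\int_{2Mr}^{4Mr}\zeta_{\mu}(z,t)\,\frac{dt}{t}\,d\mu(z)\\
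&\quad+\mu(\{z\in B(x,Mr):\dist(z,x+V)\ge r/M\}).
\end{align*}
\end{cor}

\begin{proof}
Normalise so that $x=0$, $r=1$ and $\mu(\B)=1$, and let $\delta$ be any number larger than the right hand side. If $\epsilon_{1}$ is small, then (i) holds, $\mu(B(0,5M))\lesssim1$, and $\mu(F\cap B(y,1/M))\gtrsim1$ for all $y\in V\cap B(0,2)$. So, for each such $y$, there are $z\in F\cap B(y,1/M)$ and $t\in[2M,4M]$ with $\zeta_{\mu}(z,t)\lesssim\delta$. Since $B(0,M)\subset B(z,t)\subset B(0,5M)$, \eqref{approxSym} gives (iii) with a constant multiple of $\delta$. Condition (ii) holds by the choice of $\delta$, and Proposition \ref{stability} applies.
\end{proof}

To handle the last term in the corollary, I record one more fact. If $y\in B(0,M+1)$, then for any Radon measure $\nu$,
\begin{equation}\label{nearPlane}
\nu\big(B(y,\tfrac{1}{4M})\big)>4M\|\nu-\sigma_{V}\|_{B(0,6M)}\quad\Longrightarrow\quad\dist(y,V)<\tfrac{1}{2M}.
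\end{equation}
This is seen by testing with $z\mapsto(\frac{1}{2M}-|z-y|)_{+}$.

\begin{proof}[Proof of Theorem \ref{mainDoubling}]
Suppose that the inequality fails for $C=j$, for every $j\in\N$. After normalisation, there are $D$-doubling measures $\mu_{j}$ with $0\in\spt\mu_{j}$, $\mu_{j}(\B)=1$, and
\[ A_{j}:=\int_{B(0,j)}\int_{1}^{j}\zeta_{\mu_{j}}(y,t)\,\frac{dt}{t}\,d\mu_{j}(y)<\frac{1}{j}\min_{n}\alpha^{n}_{\mu_{j}}(0,1)\le\frac1j. \]
By doubling, a subsequence converges weakly to a measure $\nu$ with $0\in\spt\nu$. If $y\in\spt\nu$, then $\liminf_{j}\mu_{j}(B(y,\eta))>0$ for every $\eta>0$. Since $A_{j}\to0$, the point $y$ is good in the sense of Lemma \ref{limits}. So $\nu$ is flat, and by the normalisation $\nu=\sigma_{V}$ for a linear subspace $V$.

By doubling and \eqref{nearPlane}, for large $j$ every point of $\spt\mu_{j}\cap B(0,M)$ is at distance less than $1/M$ from $V$. Corollary \ref{usable}, with $F=\spt\mu_{j}$, now gives $\alpha_{\mu_{j}}^{\dim V}(0,1)\lesssim A_{j}$. This is a contradiction for large $j$.
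\end{proof}

\section{Doubling and flatness of blow-ups}\label{flatness}

In this section and the next, $\mu$ is an arbitrary Radon measure, and
\[ E:=\{x\in\spt\mu:\calS(\mu)(x)<\infty\}. \]

\begin{proposition}\label{flatProp}
For $\mu$ almost every $x\in E$, there is $n(x)\in\{0,\ldots,d\}$ with the following property. Every sequence $r_{j}\to0$ has a subsequence along which $\mu_{x,r_{j}}\to\sigma_{V}$ weakly, for some linear subspace $V$ of dimension $n(x)$.
\end{proposition}

Without doubling, it is not even clear that the blow-ups are locally bounded. Let
\[ \Lambda:=4\lambda_{2}\quad\text{and}\quad q(x,r):=\frac{\mu(B(x,\Lambda r))}{\mu(B(x,r))}. \]

\begin{lemma}\label{growth}
Let $x\in E$ and $r_{j}\to0$, and assume that $\sup_{j}q(x,r_{j})<\infty$. Then $\sup_{j}\mu_{x,r_{j}}(B(0,\rho))<\infty$ for every $\rho>0$.
\end{lemma}

\begin{proof}
Let $\kappa:=\min\{2,\sqrt{\lambda_{1}}\}>1$. The claim holds for $\rho=\Lambda$, so it is enough to pass from $\rho\ge\Lambda$ to $\kappa\rho$. Since $x\in E$, there are $t_{j}\in[\rho r_{j}/\kappa,\rho r_{j}]$ with $\zeta_{\mu}(x,t_{j})\to0$. Consider the radial function $\psi(z):=(1/\lambda_{2}-|z|)_{+}$. As $r_{j}/t_{j}\le1/(2\lambda_{2})$,
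\[ \mu_{x,t_{j}}(\psi)\ge\frac{1}{2\lambda_{2}}\cdot\frac{\mu(B(x,r_{j}))}{\mu(B(x,\rho r_{j}))}\ge c>0, \]
with $c$ independent of $j$. Hence, for large $j$, there is $\lambda\in[\lambda_{1},\lambda_{2}]$ such that
\[ \frac{c}{2}\le\mu_{x,\lambda t_{j}}(\psi)\le\frac{\mu(B(x,t_{j}))}{\mu(B(x,\lambda t_{j}))}\le\frac{\mu(B(x,\rho r_{j}))}{\mu(B(x,\kappa\rho r_{j}))}. \]
This is the claim for $\kappa\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flatProp}]
By Egorov's theorem, it suffices to treat almost every point of a compact set $F\subset E$ on which
\begin{equation}\label{uniformTail}
\sup_{y\in F}\int_{0}^{r}\zeta_{\mu}(y,t)^{2}\,\frac{dt}{t}\to0\qquad\text{as }r\to0.
\end{equation}
Almost every $x\in F$ is a $\mu$-density point of $F$ and satisfies $\liminf_{r\to0}r^{-d}\mu(B(x,r))>0$. The latter implies that $\liminf_{r\to0}q(x,r)<\infty$. Fix such a point $x$.

Let $r_{j}\to0$ be any sequence along which $q(x,r_{j})$ is bounded. By Lemma \ref{growth}, a subsequence of $\mu_{j}:=\mu_{x,r_{j}}$ converges weakly to a measure $\nu\neq0$. Let $F_{j}:=T_{x,r_{j}}(F)$. By the same lemma and the density property, $\mu_{j}(B(0,\rho)\setminus F_{j})\to0$ for every $\rho$. So every point of $\spt\nu\cup\{0\}$ is a limit of points $y_{j}\in F_{j}$, and is good by \eqref{uniformTail}. Lemma \ref{limits} shows that $\nu$ is flat and that $0\in\spt\nu$. Since $\mu_{j}(\B)=1$ and $\nu(\partial\B)=0$, one has $\nu=\sigma_{V}$ for a linear subspace $V$. In particular, along the subsequence,
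\begin{equation}\label{qLimit}
q(x,tr_{j})\to\Lambda^{\dim V}\qquad\text{uniformly for }t\in[\tfrac12,1].
\end{equation}

The proof ends with a simple case of the connectedness argument of Preiss \cite{Pr}. By \eqref{qLimit}, some power $\Lambda^{n}$ is a limit point of $q(x,r)$ as $r\to0$. For all sufficiently small $r$,
\[ |q(x,r)-\Lambda^{n}|\le1\quad\Longrightarrow\quad|q(x,tr)-\Lambda^{n}|\le1\ \text{ for all }t\in[\tfrac12,1]. \]
Indeed, a sequence of counterexamples would contradict \eqref{qLimit}, because the numbers $1,\Lambda,\ldots,\Lambda^{d}$ are more than $1$ apart. By iteration, $|q(x,r)-\Lambda^{n}|\le1$ for all small $r$. So the previous paragraph applies to every sequence $r_{j}\to0$, and always gives $\dim V=n$.
\end{proof}

\section{Proof of Theorem \ref{main}(b)}\label{proofB}

The claim is that $\mu|_{E}$ is rectifiable. The function $n(x)$ is measurable, since $\Lambda^{n(x)}=\lim_{r\to0}q(x,r)$. By Proposition \ref{flatProp} and Egorov's theorem, $E$ is covered, up to a null set, by countably many compact sets $F\subset E$ with the following properties: $\calS(\mu)$ is bounded on $F$, the dimension $n(x)=n$ is constant on $F$, and
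\begin{equation}\label{uniformFlat}
\sup_{x\in F}\ \min_{\dim V=n}\|\mu_{x,r}-\sigma_{V}\|_{B(0,6M)}\to0\qquad\text{as }r\to0.
\end{equation}
Fix one such $F$ with $\mu(F)>0$. I will show that $\nu:=\mu|_{F}$ is $n$-rectifiable.

Let $V_{x,r}$ be a minimiser in \eqref{uniformFlat}. By \eqref{uniformFlat}, there is $r_{0}>0$ such that
\begin{equation}\label{doublingF}
\mu(B(y,2r))\lesssim\mu(B(y,r)),\qquad y\in F,\ 0<r<r_{0}.
\end{equation}
If $x,y\in F$ and $|x-y|<(M+1)r$, with $r$ small, then \eqref{doublingF} gives $\mu(B(y,r/(4M)))\gtrsim\mu(B(x,r))$. Hence, by \eqref{nearPlane} and \eqref{uniformFlat}, there is $0<r_{1}<\min\{r_{0},1\}/(4M)$ such that
\begin{equation}\label{FNearPlane}
\dist(y,x+V_{x,r})<\frac{r}{2M},\qquad x\in F,\ y\in F\cap B(x,(M+1)r),\ 0<r<r_{1}.
\end{equation}
If $n=0$, this says that every point of $F$ is isolated, so $\nu$ is purely atomic. Assume from now on that $n\ge1$.

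\subsection{The $\alpha$-numbers of $\mu$}
For $x\in F$ and $0<r<r_{1}$, define
\begin{align*}
a(x,r)^{2}&:=\frac{1}{\mu(B(x,r))}\int_{F\cap B(x,3r)}\int_{2Mr}^{4Mr}\zeta_{\mu}(z,t)^{2}\,\frac{dt}{t}\,d\mu(z),\\
b(x,r)&:=\frac{\mu(\{z\in B(x,Mr):\dist(z,F)\ge r/(2M)\})}{\mu(B(x,r))}.
\end{align*}
Note that $b\lesssim1$ by \eqref{doublingF}. By \eqref{FNearPlane}, a point $z\in B(x,Mr)$ with $\dist(z,x+V_{x,r})\ge r/M$ satisfies $\dist(z,F)\ge r/(2M)$. If $x$ is a density point of $F$, then Corollary \ref{usable} applies for all small $r$. Together with Cauchy--Schwarz and \eqref{doublingF}, it gives
\begin{equation}\label{alphaAB}
\alpha^{n}_{\mu}(x,r)^{2}\lesssim a(x,r)^{2}+b(x,r).
\end{equation}

Covering $B(z,Mr)$ by balls of radius $r/2$, one sees that
\[ \int_{B(z,Mr)}\frac{d\mu(x)}{\mu(B(x,r))}\lesssim1,\qquad z\in\R^{d}. \]
Moreover, a point $z$ contributes to $b(x,r)$ for some $x\in F$ only if $\dist(z,F)/M<r\le2M\dist(z,F)$. So Fubini's theorem yields
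\[ \int_{F}\int_{0}^{r_{1}}(a^{2}+b)\,\frac{dr}{r}\,d\mu\lesssim\int_{F}\calS^{2}(\mu)\,d\mu+\mu(\{z:\dist(z,F)\le1\})<\infty. \]
By \eqref{alphaAB},
\begin{equation}\label{alphaFinite}
\int_{0}^{1}\alpha_{\mu}^{n}(x,r)^{2}\,\frac{dr}{r}<\infty\qquad\text{for $\mu$ almost every }x\in F.
\end{equation}

\subsection{The $\alpha$-numbers of $\nu$}
To transfer \eqref{alphaFinite} from $\mu$ to $\nu$, I use the martingale argument of \cite{To1} and \cite[Section 6]{Or}. Fix a dyadic grid, and let $\mathbb{E}_{k}$ denote averaging with respect to $\mu$ over its cubes of side $2^{-k}$. Put
\[ D_{k}:=\mathbb{E}_{k+1}\chi_{F}-\mathbb{E}_{k}\chi_{F}\quad\text{and}\quad m_{k}:=\sum_{i\ge0}2^{-i}\,\mathbb{E}_{k}|D_{k+i}|. \]
By orthogonality,
\[ \sum_{k\ge0}\|m_{k}\|_{L^{2}(\mu)}^{2}\lesssim\sum_{k\ge0}\|D_{k}\|_{L^{2}(\mu)}^{2}\le\mu(F), \]
so $\sum_{k\ge0}m_{k}(x)^{2}<\infty$ almost everywhere.

Let $Q$ be a cube of side $2^{-k}$ containing $B(x,r)$, and let $\theta\in[0,1]$ be the value of $\mathbb{E}_{k}\chi_{F}$ on $Q$. On $Q$ one has $\chi_{F}-\theta=\sum_{i\ge k}D_{i}$ in $L^{2}(\mu)$, and $D_{i}$ has mean zero on each cube of side $2^{-i}$. Therefore
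\[ \|\nu-\theta\mu\|_{B(x,r)}\lesssim\sum_{i\ge k}2^{-i}\int_{Q}|D_{i}|\,d\mu=2^{-k}\mu(Q)\,m_{k}(x). \]
There are finitely many dyadic grids such that every ball lies in a cube of comparable size from one of them. Choose $Q$ in this way. If $x\in F$ is a density point of $F$ and $r$ is small, then $\mu(Q)\lesssim\mu(B(x,r))\lesssim\nu(B(x,r))$ by \eqref{doublingF}. Hence
\[ \alpha_{\nu}^{n}(x,r)\lesssim\alpha_{\mu}^{n}(x,r)+m_{k}(x),\qquad 2^{-k}\sim r, \]
where $m_{k}$ refers to the grid of $Q$. It follows that \eqref{alphaFinite} holds with $\nu$ in place of $\mu$.

By \eqref{doublingF}, $\nu$ satisfies the first hypothesis of Theorem \ref{ATT} at the density points of $F$. So $\nu$ is $n$-rectifiable. If $n=d$, apply Theorem \ref{ATT} to $\nu$ regarded as a measure on $\R^{d+1}$, which does not increase the $\alpha$-numbers. This proves Theorem \ref{main}(b).

\section{Part (a), and uniform rectifiability}\label{partA}

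The blow-ups are normalised by the masses of balls, and $\alpha$-numbers do not directly control such masses. The following proposition shows that they do so after integration.

\begin{proposition}\label{converse}
Let $1\le n\le d$, $\lambda>1$ and $K\ge1$. Let $F'\subset F\subset\spt\mu$ be bounded Borel sets such that, for $0<\rho\le1$,
\begin{equation}\label{regularF}
\begin{aligned}
K^{-1}\rho^{n}\le\mu(B(y,\rho))&\le K\rho^{n}, && y\in F,\\
\mu(F\cap B(y,\rho))&\ge K^{-1}\rho^{n}, && y\in F'.
\end{aligned}
\end{equation}
Let $U:=\{z:\dist(z,F)\le1\}$. Then
\[ \int_{F'}\int_{0}^{1}\zeta^{\lambda}_{\mu}(x,r)^{2}\,\frac{dr}{r}\,d\mu(x)\lesssim_{K,\lambda}\int_{F}\int_{0}^{1}\alpha^{n}_{\mu}(y,r)^{2}\,\frac{dr}{r}\,d\mu(y)+\mu(U). \]
\end{proposition}

During the proof, implicit constants and the meaning of ``small'' may depend on $K$ and $\lambda$. The right hand side above is denoted by $\mathcal{A}$.

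\subsection{Approximating planes}
The next lemma is standard, compare \cite[Section 3]{To1}.

\begin{lemma}\label{planes}
Let $y\in F$, $0<\rho\le1$ and $B=B(y,\rho)$. Let $\sigma=c\calH^{n}|_{L}$ and $\sigma'=c'\calH^{n}|_{L'}$, where $c,c'\ge0$ and the $n$-planes $L,L'$ meet $4B$. Assume that $\|\mu-\sigma\|_{B}$ and $\|\mu-\sigma'\|_{B}$ are at most $\epsilon\rho^{n+1}$. Then
\[ \dist(z,L')\le\dist(z,L)+C\epsilon(\rho+|z-y|),\qquad z\in\R^{d}. \]
If $\epsilon$ is small, then $c\sim1$.
\end{lemma}

\begin{proof}
The inequality is trivial unless $\epsilon$ is small. In that case, testing with $(\rho/2-|\cdot-y|)_{+}$ shows that $L$ meets $\frac12B$ and that $c\gtrsim1$. Testing with $(\rho-|\cdot-y|)_{+}$ then gives $c\lesssim1$.

Next, test $\sigma-\sigma'$ with $\varphi\dist(\cdot,L')$, where $\varphi$ is a Lipschitz cut-off between $\frac34B$ and $B$. This shows that the average of $\dist(\cdot,L')$ over $L\cap\frac34B$ is $\lesssim\epsilon\rho$. Since $\dist(\cdot,L')$ is the norm of an affine map, the inequality follows for $z\in L$. The general case follows by projecting $z$ to $L$.
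\end{proof}

For $y\in F$ and $k\ge0$, set
\[ \alpha_{k}(y):=\alpha^{n}_{\mu}(y,2^{-k})+2^{-k}\quad\text{and}\quad e_{k}(y):=\sum_{i\ge0}2^{-i}\alpha_{k+i}(y). \]
By \eqref{regularF}, $\alpha_{\mu}^{n}(y,2^{-k})\lesssim\alpha_{\mu}^{n}(y,r)$ for $2^{-k}\le r\le2^{-k+1}\le1$. Hence
\begin{equation}\label{sumAlpha}
\int_{F}\sum_{k\ge0}e_{k}^{2}\,d\mu\lesssim\int_{F}\sum_{k\ge0}\alpha_{k}^{2}\,d\mu\lesssim\mathcal{A}.
\end{equation}
Choose $c_{k}(y)\ge0$, and an $n$-plane $L_{k}(y)$ meeting $B(y,2^{-k})$, such that
\begin{equation}\label{choice}
\|\mu-c_{k}(y)\calH^{n}|_{L_{k}(y)}\|_{B(y,2^{-k})}\le K2^{-k(n+1)}\alpha_{k}(y).
\end{equation}
Since $\dist(x,L_{i}(x))\to0$ as $i\to\infty$, applying Lemma \ref{planes} at consecutive scales gives
\begin{equation}\label{chain1}
2^{k}\dist(x,L_{k}(x))\lesssim e_{k}(x),\qquad x\in F.
\end{equation}
If also $y\in F\cap B(x,2^{-k-1})$ and $j\ge1$, then following the chain $L_{k}(x),L_{k+1}(y),\ldots,L_{k+j}(y)$ gives
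\begin{equation}\label{chain2}
2^{k}\dist(x,L_{k+j}(y))\lesssim e_{k}(x)+\sum_{i=1}^{j}\alpha_{k+i}(y).
\end{equation}

\subsection{Reduction to the masses of balls}
For $j\ge1$, let $\phi_{j}\colon[0,\infty)\to[0,1]$ equal $1$ on $[0,1-2^{-j}]$, vanish on $[1+2^{-j},\infty)$, and be affine in between. Note that $\int_{0}^{\infty}\phi_{j}=1$. Put
\[ g_{j}^{x,\rho}(z):=\phi_{j}(|z-x|^{n}/\rho^{n})\quad\text{and}\quad w_{j}^{x,\rho}:=g_{j+1}^{x,\rho}-g_{j}^{x,\rho}. \]
For fixed $x$, all but countably many $\rho$ satisfy $\mu(\partial B(x,\rho))=0$, and then
\begin{equation}\label{series}
\Delta(x,\rho):=\rho^{-n}\big|\mu(B(x,\rho))-\mu(g_{1}^{x,\rho})\big|\le\rho^{-n}\sum_{j\ge1}|\mu(w_{j}^{x,\rho})|.
\end{equation}

Let $I_{k}:=[2^{-k}/(200\lambda),2^{-k}/(100\lambda)]$ and $J_{k}:=[2^{-k}/(200\lambda),2^{-k}/100]$. Then $r,\lambda r\in J_{k}$ for $r\in I_{k}$. I claim that
\begin{equation}\label{reduction}
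\zeta_{\mu}^{\lambda}(x,r)\lesssim e_{k}(x)+\Delta(x,r)+\Delta(x,\lambda r),\qquad x\in F,\ r\in I_{k}.
\end{equation}
One may assume that $e_{k}(x)$ is small, so that $c:=c_{k}(x)\sim1$. Let $V$ be the linear subspace parallel to $L_{k}(x)$, and let $\sigma:=c\calH^{n}|_{x+V}$. By \eqref{choice} and \eqref{chain1},
\[ \|\mu-\sigma\|_{B(x,2^{-k})}\lesssim2^{-k(n+1)}e_{k}(x). \]
Let $\rho\in J_{k}$. Since $\sigma(g_{1}^{x,\rho})=c\rho^{n}$, one has $|\mu(B(x,\rho))-c\rho^{n}|\lesssim\rho^{n}(e_{k}(x)+\Delta(x,\rho))$. Now the identity
\[ \mu(B(x,\rho))\,(\mu_{x,\rho}-\sigma_{V})=T_{x,\rho\sharp}(\mu-\sigma)+\big(c\rho^{n}-\mu(B(x,\rho))\big)\sigma_{V} \]
gives $\|\mu_{x,\rho}-\sigma_{V}\|_{\B}\lesssim e_{k}(x)+\Delta(x,\rho)$. Taking $\rho=r$ and $\rho=\lambda r$ proves \eqref{reduction}.

\subsection{A spherical Tail--Tip inequality}
For $k\ge0$ and $j\ge1$, write $\ell:=2^{-k-j}/100$ and
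\[ H_{k,j}(x,y):=\chi_{F}(y)\Big(e_{k}(x)+\sum_{i=1}^{j}\alpha_{k+i}(y)\Big)+\chi_{\{\dist(\cdot,F')\ge\ell\}}(y). \]
The first term corresponds to the tail in \cite{Or}: it collects $\alpha$-numbers along a chain of shrinking balls. The second corresponds to the tip, where only a trivial bound is available.

\begin{lemma}\label{tailTip}
For $x\in F'$ and $\rho\in J_{k}$,
\[ |\mu(w_{j}^{x,\rho})|\lesssim\int_{\{y\,:\,||y-x|-\rho|\le3\ell\}}H_{k,j}(x,y)\,d\mu(y). \]
\end{lemma}

\begin{proof}
The function $w_{j}^{x,\rho}$ is supported in the shell $||z-x|-\rho|\le2^{-j}\rho$, and $\ell\lesssim2^{-j}\rho\le\ell$. Let $\{\theta\}$ be a partition of unity on the unit sphere, associated with a maximal $2^{-j-3}$-separated set, with supports of diameter at most $2^{-j}$ and Lipschitz constants $\lesssim2^{j}$. Split $w_{j}^{x,\rho}$ into the pieces
\[ w(z):=w_{j}^{x,\rho}(z)\,\theta\Big(\frac{z-x}{|z-x|}\Big). \]
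Each piece is bounded by $1$, has Lipschitz constant $\lesssim1/\ell$, and has a support $Z$ of diameter at most $3\ell$. The $2\ell$-neighbourhoods of the sets $Z$ have bounded overlap. They lie in the domain of integration in the statement, which is contained in $B(x,2^{-k-1})$. So it suffices to bound $|\mu(w)|$ by the integral of $H_{k,j}(x,\cdot)$ over the $2\ell$-neighbourhood of $Z$.

Because the partition involves only the angular variable, polar coordinates and $\int(\phi_{j+1}-\phi_{j})=0$ give
\begin{equation}\label{cancel}
\int_{L'}w\,d\calH^{n}=0\qquad\text{for every $n$-plane $L'$ through }x.
\end{equation}

If $\dist(Z,F')\ge\ell$, the bound $|\mu(w)|\le\mu(Z)$ suffices. Otherwise, pick $y'\in F'$ with $\dist(y',Z)<\ell$. Let $y\in F\cap B(y',\ell)$ be arbitrary, so that $Z\subset B(y,5\ell)$. With $L:=L_{k+j}(y)$, I claim that
\begin{equation}\label{piece}
|\mu(w)|\lesssim\ell^{n}\big(\alpha_{k+j}(y)+2^{k}\dist(x,L)\big).
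\end{equation}
Since $\mu(Z)\lesssim\ell^{n}$, one may assume that the bracket is small. Then $c_{k+j}(y)\sim1$, and by \eqref{choice} it is enough to show that $|\int_{L}w\,d\calH^{n}|\lesssim\ell^{n}2^{k}\dist(x,L)$.

The integral vanishes if $L$ misses $Z$. If $p\in L\cap Z$, then $|p-x|\ge\rho/2$. So there is a rotation $O$ about $p$, by an angle $\lesssim2^{k}\dist(x,L)$, such that $x\in O(L)$. By \eqref{cancel},
\[ \int_{L}w\,d\calH^{n}=\int_{L}(w-w\circ O)\,d\calH^{n}. \]
The integrand on the right is $\lesssim2^{k}\dist(x,L)$ in absolute value, and vanishes outside $\overline{B}(p,3\ell)$. This proves \eqref{piece}.

By \eqref{chain2} and \eqref{piece}, $|\mu(w)|\lesssim\ell^{n}H_{k,j}(x,y)$. Averaging over $y\in F\cap B(y',\ell)$, a set of measure $\gtrsim\ell^{n}$ by \eqref{regularF}, completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{converse}]
A given point $y$ lies in the shell of Lemma \ref{tailTip} only for a set of $\rho\in J_{k}$ of logarithmic measure $\lesssim2^{-j}$. Cauchy--Schwarz and the bound $\mu(B(x,2^{-k}))\lesssim2^{-kn}$ therefore give
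\[ \int_{J_{k}}\rho^{-2n}|\mu(w_{j}^{x,\rho})|^{2}\,\frac{d\rho}{\rho}\lesssim2^{-j}\,2^{kn}\int_{B(x,2^{-k})}H_{k,j}(x,y)^{2}\,d\mu(y). \]
Combine this with \eqref{series} and the inequality $(\sum_{j}a_{j})^{2}\lesssim\sum_{j}2^{j/2}a_{j}^{2}$ to obtain
\[ \sum_{k\ge0}\int_{F'}\int_{J_{k}}\Delta(x,\rho)^{2}\,\frac{d\rho}{\rho}\,d\mu(x)\lesssim\sum_{j\ge1}2^{-j/2}\sum_{k\ge0}2^{kn}\int_{F'}\int_{B(x,2^{-k})}H_{k,j}^{2}\,d\mu(y)\,d\mu(x). \]

Fix $j$, and note that $\mu(F'\cap B(y,2^{-k}))\lesssim2^{-kn}$ for every $y\in\R^{d}$. By Fubini's theorem and \eqref{sumAlpha}, the first term of $H_{k,j}$ contributes $\lesssim j^{2}\mathcal{A}$ to the sum over $k$. The second term involves only points with $2^{-k-j}/100\le\dist(y,F')<2^{-k}$. Each $y$ satisfies this for $\lesssim j$ values of $k$, so the contribution is $\lesssim j\mu(U)$. The whole sum is thus $\lesssim\mathcal{A}$.

By \eqref{reduction} and \eqref{sumAlpha}, this settles the radii $r\le1/(100\lambda)$. The remaining radii contribute $\lesssim\mu(F')$.
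\end{proof}

\subsection{Proofs of Theorem \ref{main}(a) and Theorem \ref{mainUR}}
I need two results of Tolsa. The second is stated in \cite{To1} in the equivalent form of a sum over dyadic cubes.

\begin{thm}[{\cite[Section 2]{To2}} and \cite{To1}]\label{Tolsa}
Let $0<n<d$ be an integer.
\begin{itemize}
\item[(1)] If $\mu$ is a finite Borel measure and $\Gamma$ is an $n$-dimensional Lipschitz graph, then for $\calH^{n}$ almost every $x\in\Gamma$,
\[ \int_{0}^{1}\Big(r^{-n-1}\inf_{\sigma\in\calF_{n}}\|\mu-\sigma\|_{B(x,r)}\Big)^{2}\,\frac{dr}{r}<\infty. \]
\item[(2)] An $n$-regular measure $\mu$ is uniformly $n$-rectifiable if and only if \eqref{carleson} holds with $s=n$ and with $\alpha_{\mu}^{n}$ in place of $\zeta_{\mu}$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Since $\zeta_{\mu}\le\zeta_{\mu}^{\lambda_{1}}$, it is enough to treat $\zeta_{\mu}^{\lambda}$. The problem is local, so assume that $\mu$ is finite. If $x$ is an atom, then
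\[ \|\mu_{x,\rho}-\delta_{0}\|_{\B}\le\frac{1}{\mu(\{x\})}\int_{B(x,\rho)}\frac{|z-x|}{\rho}\,d\mu(z). \]
The right hand side is integrable with respect to $d\rho/\rho$. Since $\zeta^{\lambda}_{\mu}\le2$, the claim follows at atoms.

Now consider the $n$-rectifiable part $\mu_{n}$ of $\mu$, with $n\ge1$. One may assume that $n<d$. Indeed, a $1$-Lipschitz function vanishing outside the unit ball of $\R^{d}$ extends to such a function on $\R^{d+1}$, so regarding $\mu$ as a measure on $\R^{d+1}$ does not decrease $\zeta_{\mu}^{\lambda}$.

The measure $\mu_{n}$ is carried by countably many Lipschitz graphs, and $\lim_{r\to0}r^{-n}\mu(B(x,r))\in(0,\infty)$ at $\mu_{n}$ almost every $x$. By Theorem \ref{Tolsa}(1), $\mu_{n}$ is therefore carried by countably many bounded Borel sets $F$ on which $\int_{0}^{1}\alpha^{n}_{\mu}(y,r)^{2}\,dr/r$ is bounded and the first line of \eqref{regularF} holds for some $K$. By the density theorem, each $F$ is covered, up to a null set, by countably many sets $F'\subset F$ for which all of \eqref{regularF} holds with a larger $K$. Proposition \ref{converse} finishes the proof.
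\end{proof}

\begin{proof}[Proof of Theorem \ref{mainUR}]
Suppose first that $\mu$ is uniformly $n$-rectifiable. Rescale so that $R=1$, and apply Proposition \ref{converse} with $\lambda=\lambda_{1}$, $F'=\spt\mu\cap B(x,1)$ and $F=\spt\mu\cap B(x,2)$. Together with Theorem \ref{Tolsa}(2), this gives \eqref{carleson}.

Conversely, assume \eqref{carleson}. Since $\mu$ is doubling, Theorem \ref{mainDoubling}, Cauchy--Schwarz and Fubini's theorem show that \eqref{carleson} also holds for $\min_{n}\alpha^{n}_{\mu}$. Here the radii comparable to $R$ are handled by the bound $\alpha_{\mu}^{n}\le1$.

Next, if $n\neq s$, then $\alpha_{\mu}^{n}(x,r)$ is bounded away from zero for $x\in\spt\mu$ and $r<\diam\spt\mu$. Otherwise, some weak limit $\nu$ of blow-ups would be a limit of measures in $\calF_{n}$ in the seminorm $\|\cdot\|_{\B}$. As $0\in\spt\nu$, it would agree in $\B$ with a flat measure on an $n$-plane through $0$. This contradicts $\nu(B(0,\rho))\sim\rho^{s}$ for $0<\rho<1$.

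It follows that $s$ is an integer, since otherwise the Carleson integral of $\min_{n}\alpha_{\mu}^{n}$ would diverge. It also follows that $\alpha_{\mu}^{s}\lesssim\min_{n}\alpha_{\mu}^{n}$, with a constant depending on $\mu$. By Theorem \ref{Tolsa}(2), $\mu$ is uniformly $s$-rectifiable.
\end{proof}

\section{Sharpness of the exponent}\label{examples}

Both examples are classical product measures on $\R$. Riesz products were used for a similar purpose in \cite{ADT1}.

\begin{ex}[Part (b) fails for $p>2$]
Let $\mu$ be the law of $\sum_{k\ge1}\xi_{k}2^{-k}$, where the digits $\xi_{k}\in\{0,1\}$ are independent and $\xi_{k}=1$ with probability $\frac12+\frac{1}{4\sqrt{k}}$. The measure has no atoms, and it is singular by Kakutani's theorem \cite{Ka}. So $\mu=\mu_{u}$.

Let $l_{k}:=\lceil10\log k\rceil$. By the Borel--Cantelli lemma, for $\mu$ almost every $x$ and all large $k$, the digits in positions $k-l_{k}+1,\ldots,k$ are not all equal. Then $B(x,2^{-k})$ lies in a dyadic interval of length $2^{-k+l_{k}}$. The dyadic subintervals of length $2^{-k-l_{k}}$ of this interval have equal measures, up to a factor $1+O(k^{-1/2}\log k)$. Hence
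\[ \|\mu_{x,\rho}-\sigma_{\R}\|_{\B}\lesssim k^{-1/2}\log k,\qquad2^{-k-1}\le\rho\le2^{-k}. \]
Thus $\int_{0}^{1}\zeta_{\mu}^{\lambda}(x,r)^{p}\,dr/r<\infty$ almost everywhere, for all $p>2$ and $\lambda>1$.
\end{ex}

\begin{ex}[Part (a) fails for $p<2$]\label{exSmall}
Let $N_{k}:=2^{k^{2}}$ and $a_{k}:=1/(2\sqrt{k}\log k)$, and consider the Riesz product
\[ \mu:=\prod_{k\ge3}(1+a_{k}\cos(2\pi N_{k}x))\,dx. \]
Since $\sum a_{k}^{2}<\infty$, the partial products are bounded in $L^{2}[0,1]$, so $\mu$ is absolutely continuous.

Fix a large constant $K$, and let $K\le\rho N_{k}\le2\lambda_{2}K$. The product of the factors before the $k$th is constant on $B(x,\rho)$ up to a factor $1+O_{K}(2^{-k})$. The factors after the $k$th form a $1/N_{k+1}$-periodic measure of mean one. So, in the seminorm $\|\cdot\|_{\B}$, the blow-up $\mu_{x,\rho}$ is within $O_{K}(2^{-k})$ of the measure $(1+a_{k}\cos(2\pi N_{k}(x+\rho z)))\,dz$, normalised on $\B$.

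Let $K\le rN_{k}\le2K$, and test with $\psi(z):=\varphi(z)\cos(2\pi N_{k}(x+rz))$, where $\varphi\in C_{c}^{\infty}(\B)$ has integral one. Integration by parts gives
\[ \mu_{x,r}(\psi)-R_{\sharp}\mu_{x,\lambda r}(\psi)=\frac{a_{k}}{4}+O\Big(\frac{a_{k}}{K}\Big)+O_{K}(2^{-k}), \]
uniformly in $\lambda\in[\lambda_{1},\lambda_{2}]$ and $R=\pm1$. If $K$ is large enough, then $\zeta_{\mu}(x,r)\gtrsim_{K}a_{k}$ for all large $k$. Consequently $\int_{0}^{1}\zeta_{\mu}(x,r)^{p}\,dr/r=\infty$ for every $x\in\R$ and $0<p<2$. In particular, this rectifiable measure satisfies \eqref{ADTcond} at no point, with or without the logarithm.
\end{ex}

\end{document}
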